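\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\title[Parameters in Definitions of Types]{On the Number of Parameters in Definitions of Types over Finite Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Open Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\tp}{\mathrm{tp}}
\newcommand{\ID}{\mathrm{ID}}
\newcommand{\leng}{\mathrm{lg}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ov}{\overline}

\begin{document}

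\begin{abstract}
We show that in an o-minimal theory, a formula of independence dimension $d$ has uniform definitions of types over finite sets that use only $d$ parameters, whatever the number of its variables. This is optimal, and it proves the sample compression conjecture, in its form with bounded side information, for o-minimal classes. For semialgebraic classes we also count the side information. A class of VC-dimension $d$ described by $n$ real variables and $s$ polynomials of degree $\Delta$ has a compression scheme of total size $O(d \log (n \log s\Delta))$. In particular, classes evaluated by real algorithms with polynomially many variables and steps have schemes of size $O(d \log d)$.
\end{abstract}

\maketitle

\section{Introduction}

Guingona \cite{Gui} proved that dp-minimal theories have uniform definability of types over finite sets (UDTFS) and recorded Laskowski's question of whether all dependent theories do. Chernikov and Simon \cite{CS} showed that they do, and Eshel and Kaplan \cite{EK} proved the same for a single dependent formula. The problem that remains is to count the parameters. Definitions with $k$ parameters yield $O(|B|^k)$ types over a finite set $B$, and Sauer's Lemma yields $O(|B|^d)$, where $d$ is the independence dimension. Can we take $k = d$?

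As Johnson and Laskowski \cite{JL} explain, uniform definitions are sample compression schemes in the sense of Littlestone and Warmuth \cite{LW}. Our question is thus a definable form of the conjecture of Floyd and Warmuth \cite{FW} that a class of VC-dimension $d$ has a scheme of size $O(d)$. Moran and Yehudayoff \cite{MY} obtained size $2^{O(d)}$, and Cai et al.\ \cite{Cai} recently obtained $O(d^2 \log^2 d)$. Preprints of Y.~Huang, of W.~Huang and Lu, and of Li reduce this to $O(d^2)$ (see the accounts in \cite{HS, ZRL}). For a formula $\varphi(\ov{x}; \ov{y})$ in an o-minimal theory, $\leng(\ov{x})$ parameters suffice \cite{JL}, and the same holds in weakly o-minimal theories \cite{ADHMS}. That bound measures the presentation of the class, and it may exceed $d$ by any amount.

We prove that $d$ parameters suffice in every o-minimal theory (Theorem \ref{Thm_Omin}). In fact, the parameters can be taken to form an independent subset of the domain of the type, so only the independence dimension of that domain matters. As in \cite{JL, ADHMS}, we allow a fixed finite set of defining formulas. In learning theory one also pays for the bits that select the formula, and for semialgebraic classes we bound this cost as well. With the help of a theorem of Zhou, Rong and Lin \cite{ZRL} on finite classes, we obtain total size $O(d \log(n \log s\Delta))$, where $n$ is the number of real variables and $s$ and $\Delta$ bound the number and the degree of the polynomials (Theorem \ref{Thm_Semialg}). Earlier bounds for these classes were quadratic in $d$ or at least linear in $n$. The conjecture therefore holds up to a factor of $\log d$ for all classes of polynomial algebraic complexity. We do not settle it for arbitrary classes.

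Both proofs start from the classical fact that the indicator function of a $\varphi$-type is a linear combination of indicator functions of conjunctions of at most $d$ instances of $\varphi$. The new step is to show that when a linear combination of tame sets is nonzero, a type at which it is nonzero can be recovered from a \emph{single} summand (Theorem \ref{Thm_OneSummand}).

\subsection{Definitions}

We use the notation of \cite{Gui}. Thus $T$ is a complete theory, $\CC$ is its monster model, and formulas have no hidden parameters. For a finite $B \subseteq \CC^{\leng(\ov{y})}$, the set of $\varphi$-types over $B$ is $S_\varphi(B)$, and $B$ is \textit{$\varphi$-independent} if $|S_\varphi(B)| = 2^{|B|}$. Let $\ID(\varphi, B)$ be the largest size of a $\varphi$-independent subset of $B$, and let $\ID(\varphi)$ be the supremum of these numbers. A formula $\psi(\ov{y}; \ov{c})$ \textit{defines} a $\varphi$-type $p$ if, on the domain of $p$, it holds of exactly those $\ov{b}$ with $\varphi(\ov{x}; \ov{b}) \in p$.

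A \textit{global} type is a complete type over $\CC$, possibly in imaginary variables. Let $P$ be a $\emptyset$-definable set in $\CC^{\mathrm{eq}}$. A family $(p_e)_{e \in P}$ of global types is \textit{uniformly definable} if, for each formula $\chi$, the set $\{ (\ov{b}, e) : \chi(\ov{x}; \ov{b}) \in p_e \}$ is $\emptyset$-definable. An \textit{index set} is a finite disjoint union of Cartesian powers of $\CC$, the zeroth power being allowed. Definability on an index set is understood piece by piece.

A \textit{concept class} on a set $X$ is a set of functions $X \to 2$. A \textit{sample} is the restriction of a concept to a finite set, and its \textit{examples} are the pairs in its graph. A \textit{compression scheme} assigns to each sample a set of its examples and a string of bits, from which a fixed rule reconstructs a function $X \to 2$ extending the sample. Its \textit{size} is the maximum, over all samples, of the number of examples plus the number of bits. Logarithms written $\log$ are to base $2$.

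\subsection{Independent Sets and Linear Relations}

Let $\Theta$ be a nonempty set and $(U_b)_{b \in B}$ a finite family of sets. Call $S \subseteq B$ \textit{independent} if the sets $U_b$ with $b \in S$ cut $\Theta$ into $2^{|S|}$ nonempty parts. Put
\[
 X_S = \Theta \cap \bigcap_{b \in S} U_b .
\]
The next lemma underlies the algebraic proofs of Sauer's Lemma \cite{FP, Gur, Smo}.

\begin{lem}\label{Lem_Interpolation}
If $V \subseteq \Theta$ is a Boolean combination, inside $\Theta$, of the sets $U_b \cap \Theta$, then there are integers $a_S$ such that
\begin{equation}\label{Eq_Relation}
 1_V = \sum_{S \subseteq B \text{ independent}} a_S 1_{X_S}.
\end{equation}
\end{lem}

\begin{proof}
Let $u_b$ be the indicator function of $U_b$ on $\Theta$. Then $1_V$ is a multilinear polynomial in the $u_b$ with integer coefficients. If $S$ is not independent, some pattern $\sigma : S \to 2$ does not occur, so $\prod_{b \in S} (u_b - 1 + \sigma(b)) = 0$. This expresses $\prod_{b \in S} u_b$ as an integer combination of monomials of lower degree. Repeating the substitution eliminates all sets that are not independent.
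\end{proof}

This already shows, for any formula, that there are enough small subsets to name all the realizations that we need.

\begin{prop}\label{Prop_Amortized}
For $i < k$, let $p_i$ be a $\varphi$-type over a finite set $B_i$. Let $D$ be the number of $\varphi$-independent sets contained in at least one $B_i$. Then some set of at most $D$ tuples contains a realization of every $p_i$.
\end{prop}

\begin{proof}
By Lemma \ref{Lem_Interpolation}, the indicator functions of the sets $p_i(\CC)$ lie in a rational vector space of functions of dimension at most $D$. There is a set of at most $D$ points on which no nonzero member of this space vanishes identically.
\end{proof}

Proposition \ref{Prop_Amortized} does not attach the realization of $p_i$ to a subset of $B_i$ itself. For arbitrary classes this cannot be done. Hanneke and Shaeiri \cite{HS} show that if the reconstructed function must be a concept, then $2^{\Omega(d)}$ examples may be needed, even on finite domains and with any prescribed number of bits. We now show that o-minimality removes this obstruction.

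\section{Basic properties of curves and chains}\label{Section_Curves}

In this section and the next, $T$ is o-minimal and the order is dense without endpoints. We use the standard dimension theory of definable sets and tuples \cite{vdD}. Fix a $\emptyset$-definable set $P$ in $\CC^{\mathrm{eq}}$.

A \textit{curve} is a definable partial function from $\CC$ to $P$. No continuity is required. Two curves \textit{agree at $t$} if both are undefined at $t$ or both have the same value there. They \textit{agree before $t$} if they agree on some interval $(s,t)$, and they \textit{agree near $t$} if they agree on some open interval containing $t$.

If two curves agree and then separate, the point of separation is definable from the pair. The following lemma says that it is definable from one of them alone.

\begin{lem}\label{Lem_Continuation}
Let $g$ and $h$ be curves defined over real tuples $\ov{a}$ and $\ov{b}$ respectively, and let $t \notin \dcl(\ov{a}) \cup \dcl(\ov{b})$. If $g$ and $h$ agree before $t$, then they agree near $t$.
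\end{lem}

\begin{proof}
Write $g = g_{\ov{a}}$ and $h = h_{\ov{b}}$ as members of $\emptyset$-definable families. For a curve $f$ and a point $r$, let $D(f,r)$ be the larger of the dimensions of the sets
\[
 \{ \ov{c} : g_{\ov{c}} \text{ agrees with } f \text{ near } r \}
 \quad \text{and} \quad
 \{ \ov{c} : h_{\ov{c}} \text{ agrees with } f \text{ near } r \}.
\]
Both $D(g,t)$ and $D(h,t)$ are natural numbers. Suppose that $g$ and $h$ do not agree near $t$. We show that $D(g,t) > D(h,t)$, which is absurd because the hypotheses are symmetric.

Choose a curve $f$ in one of the two families that agrees with $h$ near $t$ and whose index $\ov{c}$ satisfies $\dim(\ov{c} / \ov{a}\ov{b}t) = D(h,t)$. Then $f$ agrees with $g$ on some interval $(s,t)$, but not near $t$. So $t$ is a boundary point of the set on which they agree, and $t \in \dcl(\ov{a}\,\ov{c})$. Since $t \notin \dcl(\ov{a})$, additivity of dimension gives
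\[
 \dim(\ov{c}/\ov{a}) = \dim(\ov{c}t/\ov{a}) = \dim(\ov{c}/\ov{a}t) + 1 \ge D(h,t) + 1 .
\]
Every formula in $\tp(t/\ov{a})$ holds on an interval around $t$. By saturation, there is $t' \in (s,t)$ with $\tp(t'/\ov{a}) = \tp(t/\ov{a})$ and $t' \notin \dcl(\ov{a}\,\ov{c})$. The curve $f$ agrees with $g$ near $t'$, so
\[
 D(g,t) = D(g,t') \ge \dim(\ov{c}/\ov{a}t') = \dim(\ov{c}/\ov{a}) > D(h,t). \qedhere
\]
\end{proof}

\begin{cor}\label{Cor_Exceptional}
Let $(g_v)$ be a $\emptyset$-definable family of curves, where $v$ ranges over an index set. There is a $\emptyset$-definable family of finite sets $E(v) \subseteq \CC$, of bounded size, such that:
\begin{itemize}
 \item[(i)] $E(v)$ contains the boundary of the domain of $g_v$;
 \item[(ii)] if $t \notin E(v) \cup E(v')$ and $g_v$ and $g_{v'}$ agree before $t$, then they agree near $t$.
\end{itemize}
\end{cor}

\begin{proof}
By Lemma \ref{Lem_Continuation} and compactness, (ii) holds when $E(v)$ consists of the values at $v$ of suitably chosen finitely many $\emptyset$-definable partial functions. Add the boundary points, whose number is bounded by uniform finiteness.
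\end{proof}

We add finite sets modulo $2$, so that $+$ and $\sum$ denote symmetric difference. In all such expressions, an element that is undefined is omitted.

\begin{defn}
A \textit{chain} on a $\emptyset$-definable set $W$ with values in $P$ is a function of the form $F(w) = \sum_{j < N} \{ g_j(w) \}$, where each $g_j$ is a $\emptyset$-definable partial function from $W$ to $P$.
\end{defn}

The next lemma removes one variable from a chain in a way that respects sums. The objects that it produces do not depend on the number of summands.

\begin{lem}\label{Lem_OneVariable}
Let $W$ be an index set and $F$ a chain on $W \times \CC$ with values in $P$. There are a $\emptyset$-definable set $P'$ in $\CC^{\mathrm{eq}}$, a uniformly definable family $(\sigma_e(t,z))_{e \in P'}$ of global types on $\CC \times P$, and a chain $F'$ on $W$ with values in $P'$, with the following property. Given any $w_0, \dots, w_{k-1} \in W$, put
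\[
 G(t) = \sum_{i<k} F(w_i, t) \quad \text{and} \quad G' = \sum_{i<k} F'(w_i).
\]
\begin{itemize}
 \item[(i)] If $G$ is identically empty, then $G' = \emptyset$.
 \item[(ii)] Otherwise there is a global type $\tau(t)$ implying $G(t) \neq \emptyset$ such that every global completion of $\tau(t) \cup \{ z \in G(t) \}$ is $\sigma_e$ for some $e \in G'$. In particular, $G' \neq \emptyset$.
\end{itemize}
\end{lem}

\begin{proof}
Write $F(w,t) = \sum_{j<N} \{ g_{(j,w)}(t) \}$. Apply Corollary \ref{Cor_Exceptional} to the curves $g_v$, where $v = (j,w)$.

For $t \in \CC$, let $t^-$ and $t^+$ be the global types immediately to the left and right of $t$, and identify $t$ with the type that it realizes. Let $-\infty$ be the global type below $\CC$. If $\tau$ is one of these types and $g_v$ is defined on $\tau$, let $[g_v]_\tau$ be the germ of $g_v$ at $\tau$, regarded as an imaginary element that also records $\tau$. Let $P'$ be the set of these germs for $\tau$ of the form $-\infty$, $t$ or $t^+$. For $e = [g_v]_\tau \in P'$, let $\sigma_e$ be the complete type determined by $\tau(t)$ and $z = g_v(t)$. It depends only on $e$, and these types form a uniformly definable family.

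We next choose a default continuation for each germ $\gamma$ at a type $t^-$. If $\gamma = [g_v]_{t^-}$ for some $v$ with $t \notin E(v)$, put
\[
 \kappa(\gamma) = \{ [g_v]_t, [g_v]_{t^+} \}.
\]
By Corollary \ref{Cor_Exceptional} (ii), this does not depend on the choice of $v$. If there is no such $v$, put $\kappa(\gamma) = \emptyset$. The function $\kappa$ is $\emptyset$-definable. Now record where a curve starts and where it departs from the default:
\begin{equation}\label{Eq_Defect}
 \delta(v) = \{ [g_v]_{-\infty} \} + \sum_{t \in \CC} \Big( \{ [g_v]_t, [g_v]_{t^+} \} + \kappa([g_v]_{t^-}) \Big).
\end{equation}
Here $\kappa$ of an undefined germ is $\emptyset$. The summand for $t$ is empty when $t \notin E(v)$. Indeed, if $g_v$ is defined on $t^-$, this is the definition of $\kappa$, and otherwise $g_v$ is undefined near $t$ by Corollary \ref{Cor_Exceptional} (i). Listing $E(v)$ in increasing order shows that $\delta$ is a chain. Hence so is $F'(w) = \sum_{j<N} \delta(j,w)$.

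Fix $w_0, \dots, w_{k-1}$, and put $G[\tau] = \sum_{i,j} \{ [g_{(j,w_i)}]_\tau \}$. Two curves have the same germ at $\tau$ exactly when they have the same value at a realization of $\tau$. So evaluation at such a realization $t^*$ is a bijection from $G[\tau]$ to $G(t^*)$. Summing \eqref{Eq_Defect}, and cancelling equal germs at $t^-$ in pairs, we obtain
\begin{equation}\label{Eq_Linear}
 G' = G[-\infty] + \sum_{t \in \CC} \Big( G[t] + G[t^+] + \sum_{\gamma \in G[t^-]} \kappa(\gamma) \Big).
\end{equation}
This proves (i).

For (ii), let $I = \{ t : G(t) \neq \emptyset \}$, a nonempty definable set. If $I$ is unbounded below, take $\tau = -\infty$. Otherwise let $t = \inf I$, and take $\tau = t$ if $t \in I$ and $\tau = t^+$ if not. In the last two cases $G[t^-] = \emptyset$. In every case $G[\tau]$ is nonempty and, by \eqref{Eq_Linear}, is contained in $G'$. The completions in (ii) are exactly the types $\sigma_e$ with $e \in G[\tau]$.
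\end{proof}

\begin{rem}\label{Rem_Transfer}
The properties in Corollary \ref{Cor_Exceptional} are first-order. So the formulas that define $P'$, $\sigma_e$ and $F'$ also satisfy Lemma \ref{Lem_OneVariable} in any larger monster model.
\end{rem}

\section{O-minimal Theories}

The goal of this section is the following theorem.

\begin{thm}\label{Thm_Omin}
Let $T$ be o-minimal and let $\varphi(\ov{x}; \ov{y})$ be a formula. There is a finite set of formulas $\Psi$ with the following property. For every finite $B$ and every $p \in S_\varphi(B)$, there are a $\varphi$-independent set $\{ \ov{c}_0, \dots, \ov{c}_{r-1} \} \subseteq B$ of size $r$ and a formula $\psi(\ov{y}; \ov{z}_0, \dots, \ov{z}_{r-1}) \in \Psi$ such that $\psi(\ov{y}; \ov{c}_0, \dots, \ov{c}_{r-1})$ defines a global $\varphi$-type extending $p$. In particular, $p$ is defined with at most $\ID(\varphi, B) \le \ID(\varphi)$ parameters from $B$.
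\end{thm}

We argue by induction on $\leng(\ov{x})$. In the usual reduction of UDTFS to one variable \cite{Gui}, each variable contributes new parameters. To avoid this, we carry a sum through the whole induction and select a summand only at the end.

\begin{prop}\label{Prop_Induction}
Let $Q$ be an index set and $F$ a chain on $Q \times \CC^n$ with values in $P$. There are a uniformly definable family $(\pi_a(\ov{x}, z))_{a \in P^*}$ of global types on $\CC^n \times P$ and finitely many $\emptyset$-definable partial functions $\lambda_\ell : Q \to P^*$ with the following property. Suppose that $q_0, \dots, q_{k-1} \in Q$ and that $G(\ov{x}) = \sum_{i<k} F(q_i, \ov{x})$ is not identically empty. Then there is a global type $p(\ov{x})$ implying $G(\ov{x}) \neq \emptyset$ such that every global completion of $p(\ov{x}) \cup \{ z \in G(\ov{x}) \}$ is $\pi_{\lambda_\ell(q_i)}$ for some $\ell$ and some $i < k$.
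\end{prop}

\begin{proof}
If $n = 0$, let $P^* = P$, let $\pi_a$ be the type realized by $a$, and let the $\lambda_\ell$ be the functions that make up $F$.

Let $n > 0$ and write $\ov{x} = (\ov{u}, t)$. Apply Lemma \ref{Lem_OneVariable} with $W = Q \times \CC^{n-1}$ to obtain $P'$, $(\sigma_e)$ and $F'$. Apply the induction hypothesis to $F'$ to obtain types $(\pi'_a(\ov{u}, e))_{a \in P^*}$ and functions $\lambda_\ell$. We keep $P^*$ and the $\lambda_\ell$.

Let $\CC'$ be a sufficiently saturated elementary extension of $\CC$. To define $\pi_a$, realize $\pi'_a$ by $(\ov{u}, e)$ in $\CC'$, realize the type $\sigma_e$ over $\CC'$ by $(t,z)$, and put $\pi_a = \tp(\ov{u}, t, z / \CC)$. For any formula $\chi$, membership of $\chi(\ov{u}, t, z; \ov{b})$ in $\sigma_e$ is expressed by a fixed formula in $(\ov{u}, e, \ov{b})$. Membership of that formula in $\pi'_a$ is expressed by a fixed formula in $(\ov{b}, a)$. So the $\pi_a$ are well defined and form a uniformly definable family.

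Now suppose that $G$ is not identically empty. By Lemma \ref{Lem_OneVariable} (ii), neither is $G'(\ov{u}) = \sum_i F'(q_i, \ov{u})$. Let $p'(\ov{u})$ be the type given by the induction hypothesis for $G'$, and let $\ov{u}^*$ realize it in $\CC'$. Since $G'(\ov{u}^*) \neq \emptyset$, Lemma \ref{Lem_OneVariable} (i) and Remark \ref{Rem_Transfer} show that $G(\ov{u}^*, \cdot)$ is not identically empty. Let $\tau$ be the type over $\CC'$ given by part (ii) of that lemma, let $t^*$ realize $\tau$, and put $p = \tp(\ov{u}^*, t^* / \CC)$. Then $p$ implies $G(\ov{x}) \neq \emptyset$.

Because the values of $G$ are finite, any completion of $p \cup \{ z \in G(\ov{x}) \}$ is realized by $(\ov{u}^*, t^*, z^*)$ for some $z^* \in G(\ov{u}^*, t^*)$. By the choice of $\tau$, we have $\tp(t^*, z^* / \CC') = \sigma_e$ for some $e \in G'(\ov{u}^*)$. By the choice of $p'$, we have $\tp(\ov{u}^*, e / \CC) = \pi'_{\lambda_\ell(q_i)}$ for some $\ell$ and $i$. The completion is therefore $\pi_{\lambda_\ell(q_i)}$.
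\end{proof}

\begin{thm}\label{Thm_OneSummand}
Let $T$ be o-minimal and let $(X_q)_{q \in Q}$ be a $\emptyset$-definable family of subsets of $\CC^n$, where $Q$ is an index set. There are a uniformly definable family of global types $(p_a)_{a \in P^*}$ and finitely many $\emptyset$-definable partial functions $\lambda_\ell : Q \to P^*$ such that every nonempty symmetric difference
\[
 X_{q_0} \mathbin{\triangle} \cdots \mathbin{\triangle} X_{q_{k-1}},
\]
of any length $k$, belongs to $p_{\lambda_\ell(q_i)}$ for some $\ell$ and some $i < k$.
\end{thm}

\begin{proof}
Let $P$ have one element. Put $F(q, \ov{x}) = P$ if $\ov{x} \in X_q$ and $F(q, \ov{x}) = \emptyset$ otherwise. Then $\sum_i F(q_i, \ov{x})$ is nonempty exactly on the symmetric difference. Apply Proposition \ref{Prop_Induction}, and let $p_a$ be the restriction of $\pi_a$ to the variables $\ov{x}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Omin}]
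O-minimal theories are dependent, so $\ID(\varphi)$ is finite. Let $Q$ be the index set of all sequences $q = (\ov{c}_0, \dots, \ov{c}_{r-1})$ of $\leng(\ov{y})$-tuples with $0 \le r \le \ID(\varphi)$. Let $X_q$ be defined by $\bigwedge_{j<r} \varphi(\ov{x}; \ov{c}_j)$, and apply Theorem \ref{Thm_OneSummand}. For each $r$ and $\ell$, put into $\Psi$ a formula $\psi_{r,\ell}(\ov{y}; q)$, with $q$ of length $r$, which says that $\lambda_\ell(q)$ is defined and $\varphi(\ov{x}; \ov{y}) \in p_{\lambda_\ell(q)}$.

Let $p \in S_\varphi(B)$ and let $V$ be its set of realizations. Reducing \eqref{Eq_Relation} modulo $2$ expresses $V$ as a symmetric difference of sets $X_{q_i}$, where each $q_i$ enumerates a $\varphi$-independent subset of $B$. Since $V$ is nonempty, it belongs to some $p_{\lambda_\ell(q_i)}$. The $\varphi$-part of this global type extends $p$, and it is defined by $\psi_{r,\ell}(\ov{y}; q_i)$, where $r$ is the length of $q_i$.
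\end{proof}

The bound is optimal in every o-minimal theory and for every $d$. The formula $\bigvee_{j<d} x_j = y$ has independence dimension $d$ and at least $\binom{|B|}{d}$ types over $B$, whereas finitely many formulas with $d-1$ parameters define only $O(|B|^{d-1})$ types.

In the following corollary the set $X$ need not be definable, and $d$ may be much smaller than $\ID(\varphi)$.

\begin{cor}\label{Cor_Compression}
Let $M$ be an o-minimal structure, let $X \subseteq M^{\leng(\ov{y})}$, and let $\mathcal{C}$ be the class of indicator functions on $X$ of the sets $\varphi(\ov{a}; M)$. If $\mathcal{C}$ has VC-dimension $d$, then it has a compression scheme that keeps at most $d$ examples and uses a number of bits depending only on $\varphi$ and the theory of $M$. If $X$ is finite, the reconstructed function can be taken in $\mathcal{C}$.
\end{cor}

\begin{proof}
Keep the examples at $\ov{c}_0, \dots, \ov{c}_{r-1}$. Use the bits to specify $\psi$ and the arrangement of these points relative to a fixed linear order of $X$. If $X$ is finite, the restriction of a global $\varphi$-type to $X$ is realized in $M$.
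\end{proof}

\section{Semialgebraic Classes}

Fix integers $n \ge 1$ and $s, \Delta \ge 2$. Let $X$ be any set. Suppose that $\Theta \neq \emptyset$ and the sets $U_b$, for $b \in X$, are subsets of $\RR^n$, each a Boolean combination of sign conditions on at most $s$ polynomials of degree at most $\Delta$. The polynomials may depend on $b$ in any way. Let
\[
 \mathcal{C} = \{ b \mapsto 1_{U_b}(\theta) : \theta \in \Theta \}.
\]

\begin{thm}\label{Thm_Semialg}
If $\mathcal{C}$ has VC-dimension $d \ge 1$, then it has a compression scheme of size $O(d \log(n \log s\Delta))$, with an absolute implied constant.
\end{thm}

The previous section gives no useful bound on $|\Psi|$, so we use \eqref{Eq_Relation} in a different way. Call a quantity \textit{controlled} if it is at most $(sd\Delta)^{(2n)^C}$ for an absolute constant $C$. A product of $O(n)$ uniformly controlled quantities is controlled. The main work is the following proposition.

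\begin{prop}\label{Prop_Lists}
To each pair $S, S' \subseteq X$ of sets of size at most $d$ one can assign a set $L(S,S')$ of functions $X \to 2$ such that:
\begin{itemize}
 \item[(i)] $|L(S,S')|$ is controlled;
 \item[(ii)] on every finite set, each member of $L(S,S')$ agrees with some concept;
 \item[(iii)] every sample, with domain $B$, is extended by a member of $L(S,S')$ for some $S, S' \subseteq B$.
\end{itemize}
\end{prop}

Given a sample with domain $B$, let $V \subseteq \Theta$ be the nonempty set of points whose concepts extend it. Then \eqref{Eq_Relation} holds on $\RR^n$, with $|S| \le d$ in every term. One term will locate a component $Y$ of the Zariski closure of $V$. A second will locate a generic type of $Y$ that lies in $V$. We write $\mathcal{H}(S)$ for the set of at most $s(d+1)$ polynomials that describe $\Theta$ and the sets $U_b$ with $b \in S$.

We use basic semialgebraic geometry from \cite{BCR} and the following standard bounds (see Chapters 7 and 14 of \cite{BPR}).

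\begin{fact}\label{Fact_Bounds}
Let $m, D \ge 2$, and consider $m$ polynomials of degree at most $D$ in $N$ real variables.
\begin{itemize}
 \item[(i)] The sets defined by their sign conditions have $(mD)^{O(N)}$ connected components in total.
 \item[(ii)] A prenex formula in these polynomials with at most four blocks of quantifiers is equivalent to a quantifier-free formula in which the number and the degrees of the polynomials are at most $(mD)^{(2N)^{O(1)}}$.
\end{itemize}
\end{fact}

By a \textit{real variety} we mean an irreducible closed subvariety of affine $n$-space over $\RR$ whose real points are Zariski dense. Its degree is that of its complexification. To find $Y$, we integrate \eqref{Eq_Relation} with respect to the Euler characteristic, as in \cite{Viro}, and use the critical point method of \cite{BPR}.

\begin{lem}\label{Lem_Variety}
To each $S \subseteq X$ of size at most $d$ one can assign a set $\mathcal{Y}(S)$ of real varieties, with controlled sum of degrees, such that the following holds. For every sample, some $S \subseteq B$ and some $Y \in \mathcal{Y}(S)$ are such that $V \cap Y$ is Zariski dense in $Y$.
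\end{lem}

\begin{proof}
Any function of the signs of the members of $\mathcal{H}(S)$ is a linear combination of the signs of the products $\prod_{h \in \mathcal{H}(S)} h^{\alpha_h}$ with $\alpha_h \in \{0,1,2\}$. Also, $\mathrm{sgn}(g) = 1_{\{-g \le 0\}} - 1_{\{g \le 0\}}$. So the functions $1_{\{g \le 0\}}$, where $\pm g$ is such a product, span the space of functions of these signs. By Fact \ref{Fact_Bounds} (i), this space has controlled dimension. Choose a set $\mathcal{G}(S)$ of polynomials $g$ that gives a basis. It has controlled size, its members have degree at most $2s(d+1)\Delta$, and $1_{X_S}$ is a linear combination of the corresponding functions.

Fix $g \in \mathcal{G}(S)$ and $e < n$. Split the coordinates into $u \in \RR^e$ and $x \in \RR^k$, where $k = n - e$. For $a \in \RR^k$, let $K(a,\rho) = \{ x : |x-a|^2 \le \rho \}$, and let
\[
 \Cr(u,a,\epsilon) = \{ |x-a|^2 : g(u,x) = \epsilon \text{ and } \nabla_x g(u,x) \wedge (x-a) = 0 \}.
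\]
Let $J_g(u,a)$ be the set of $\rho$ such that, for every $\eta > 0$, some $\Cr(u,a,\epsilon)$ with $0 < \epsilon < \eta$ meets $(\rho - \eta, \rho + \eta)$.

Fix $u$ and $a$. By the semialgebraic Sard theorem, every small $\epsilon > 0$ is a regular value of $g(u,\cdot)$, and then $\Cr(u,a,\epsilon)$ is the finite set of critical values of $|x-a|^2$ on the level set. The corresponding pairs $(\epsilon, \rho)$ form a semialgebraic set of dimension at most one, which has finite frontier. Hence $J_g(u,a)$ is finite.

Let $\chi$ be the additive Euler characteristic of semialgebraic sets, which is the usual one on compact sets. We claim that
\begin{equation}\label{Eq_Euler}
 \rho \mapsto \chi\big( \{ x : g(u,x) \le 0 \} \cap K(a,\rho) \big)
\end{equation}
is locally constant at every $\rho > 0$ outside $J_g(u,a)$. Take an interval of positive numbers around $\rho$ that misses $\Cr(u,a,\epsilon)$ for all small $\epsilon$, and take $\rho_1 < \rho_2$ in it. By Hardt triviality and the equality $\chi((0,\epsilon]) = 0$, replacing $g \le 0$ by $g \le \epsilon$ for small $\epsilon$ changes the value of \eqref{Eq_Euler} at neither $\rho_1$ nor $\rho_2$. The set $\{ x : g(u,x) \le \epsilon \}$ is a manifold with boundary. Neither the proper function $|x-a|^2$ on it nor its restriction to the boundary has a critical value in $[\rho_1,\rho_2]$. So the two sublevel sets are homotopy equivalent, which proves the claim.

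Now define
\[
 A_g = \{ (u,x) : |x-a|^2 \in J_g(u,a) \text{ for all } a \text{ in some open ball} \}.
\]
For fixed $u$, the set $\{ (a,\rho) : \rho \in J_g(u,a) \}$ has dimension at most $k$, so some nonzero polynomial vanishes on it. If $(u,x) \in A_g$, then $\rho - |x-a|^2$ divides this polynomial. Thus each fiber of $A_g$ is finite, and $\dim A_g \le e$.

The $e$-dimensional components of the Zariski closure of $A_g$ have controlled sum of degrees. Indeed, a generic linear projection to $\RR^{e+1}$ maps them birationally onto distinct hypersurfaces of the same degrees. The image of $A_g$ has empty interior. It is defined by an $\exists\forall\exists$ formula with $O(n)$ variables and $O(n^2)$ polynomials of degree $O(sd\Delta)$. Eliminate quantifiers by Fact \ref{Fact_Bounds} (ii). A point of the image at which none of the resulting nonzero polynomials vanished would be an interior point. So their product, which has controlled degree, vanishes on all these hypersurfaces.

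Let $\mathcal{Y}(S)$ consist of affine $n$-space and all of these components, for all $g \in \mathcal{G}(S)$ and all splittings of the coordinates. The sum of the degrees is controlled.

Given a sample, let $e = \dim V$ and let $Y$ be an $e$-dimensional component of the Zariski closure of $V$. We may assume that $e < n$. Split the coordinates so that those in $u$ are algebraically independent on $Y$. The set of $u$ for which the fiber $V_u$ is infinite has dimension less than $e$. So the points $(u,x) \in V \cap Y$ with $V_u$ finite are Zariski dense in $Y$.

Take such a point and any $a \neq x$. The function $\rho \mapsto \chi(V_u \cap K(a,\rho))$ counts points, so it jumps at $|x-a|^2$. By \eqref{Eq_Relation} and the additivity of $\chi$, it is a linear combination of functions \eqref{Eq_Euler} with $g \in \mathcal{G}(S)$ and $S \subseteq B$. Therefore $|x-a|^2 \in J_g(u,a)$ for one of these finitely many $g$. For some $g$ this holds on an open ball of values of $a$, and then $(u,x) \in A_g$. Since $Y$ is irreducible, it lies in the Zariski closure of a single $A_g$, of which it is an $e$-dimensional component.
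\end{proof}

For the second step we use residues modulo $2$ on real spectra and their relation to fans of orderings. These tools are standard in real algebraic geometry (see \cite{ABR, Sch}).

Let $Z$ be a real variety, and let $\Ord(Z)$ be the set of orderings of its function field $\RR(Z)$. An ordering assigns a sign to every polynomial, so it is a complete type over $\RR$. A semialgebraic subset of $Z(\RR)$ belongs to one of these types if and only if it is Zariski dense in $Z$. Call $f : \Ord(Z) \to \mathbb{F}_2$ \textit{constructible} if it depends only on the signs of finitely many nonzero elements of $\RR(Z)$.

By a \textit{divisor} of $Z$ we mean a real variety $Z' \subseteq Z$ of codimension one that is not contained in the singular locus of $Z$. The local ring of $Z$ along $Z'$ is a discrete valuation ring with residue field $\RR(Z')$. By the Baer--Krull theorem, each $p \in \Ord(Z')$ has exactly two lifts $p_+, p_- \in \Ord(Z)$, one for each sign of a uniformizer $\pi$. If $w$ is a unit, the sign of $\pi^j w$ at $p_\pm$ is $(\pm 1)^j$ times the sign at $p$ of the residue of $w$. The \textit{residue} of $f$ along $Z'$ is
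\[
 \partial_{Z'} f(p) = f(p_+) + f(p_-).
\]
This operation is linear, does not depend on $\pi$, and preserves constructibility.

\begin{lem}\label{Lem_Residue}
Each real variety $Z$ has a set $\Omega(Z) \subseteq \Ord(Z)$ of size at most $(2 \deg Z)^{O(n)}$ with the following property. If $f$ is constructible and nonzero, and all of its residues are zero, then $f$ is nonzero somewhere on $\Omega(Z)$.
\end{lem}

\begin{proof}
Each connected component of the manifold $M = Z_{\reg}(\RR)$ is Zariski dense in $Z$. Form $\Omega(Z)$ by choosing one ordering on each component. If $Z$ is affine $n$-space, there is one component. Otherwise, a generic linear projection maps $Z$ finitely and birationally onto a hypersurface $\{h = 0\}$ of degree $\deg Z$, and it is an isomorphism over the smooth locus of that hypersurface. So the real set $\{ h = 0, |\nabla h|^2 > 0 \}$ is homeomorphic to a dense open subset of $M$. The bound on $|\Omega(Z)|$ follows from Fact \ref{Fact_Bounds} (i).

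Write $f$ as a function of the signs of polynomials $h_1, \dots, h_m$, none vanishing identically on $Z$. Let $H \subseteq Z$ be the zero locus of their product. The same rule defines a locally constant function $\tilde{f}$ on $M \setminus H$.

The components of $H$ that are not divisors meet $M$ in sets of codimension at least two. Let $Z'$ be a component that is a divisor, with uniformizer $\pi$. Near any real point of $Z'$ outside a proper subvariety, $H$ coincides with $Z'$, the function $\pi$ is a local coordinate on $M$ defining $Z'$, and each $h_i$ is a power of $\pi$ times a nonvanishing regular function. The sum of the values of $\tilde{f}$ on the two sides of $Z'$ is computed from the signs of these regular functions by the rule that defines $\partial_{Z'} f$. Since $\partial_{Z'} f = 0$, the two values agree outside a proper subvariety of $Z'$.

Thus $\tilde{f}$ extends to a locally constant function off a closed semialgebraic subset of $M$ of codimension at least two. Such a set disconnects no component of $M$. So $f$ is constant on the orderings lying on any one component, and every ordering lies on some component.
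\end{proof}

A \textit{flag} on $Y$ is a sequence $Y = Z_0 \supset Z_1 \supset \dots \supset Z_r$, with $r \ge 0$, in which each variety is a divisor of the previous one. It is \textit{active} for a semialgebraic set $A$ if
\[
 \partial_{Z_r} \cdots \partial_{Z_1} 1_A \neq 0,
\]
where $1_A$ is regarded as a function $\Ord(Y) \to \mathbb{F}_2$. Initial segments of an active flag are active. We bound the degree of each $Z_i$ directly in terms of $Y$, so that the estimates do not compound along the flag.

\begin{lem}\label{Lem_Flags}
Let $Y$ be a real variety, and let $A$ be described by $m \ge 1$ polynomials of degree at most $\Delta$. Every variety in a flag on $Y$ that is active for $A$ has degree at most $\Delta^n \deg Y$. The number of these flags is at most $(n+1)\big(2 (m\Delta)^n \deg Y\big)^n$.
\end{lem}

\begin{proof}
Let $K = \RR(Y)$ and $e = \dim Y$, and consider an active flag $Z_0 \supset \dots \supset Z_r$ with $r \ge 1$. Composing its discrete valuations gives a valuation $v_r$ on $K$, trivial on $\RR$, with residue field $\RR(Z_r)$ and value group $\Gamma \cong \ZZ^r$. By Baer--Krull, the group of characters $\xi : \Gamma \to \{\pm 1\}$ acts simply transitively on the $2^r$ lifts of any ordering of $\RR(Z_r)$. The character $\xi$ multiplies the sign of $h$ by $\xi(v_r(h))$. The iterated residue of $1_A$ is the sum of $1_A$ over these lifts.

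Consider the polynomials describing $A$ that are nonzero in $K$. Their values span $\Gamma / 2\Gamma$. Otherwise some nontrivial $\xi$ would preserve all of their signs, the lifts would cancel in pairs, and the flag would not be active. Hence there are $h_1, \dots, h_r$ among these polynomials whose values are linearly independent over $\mathbb{Q}$.

Choose generic linear forms $\ell_1, \dots, \ell_{e-r}$, so that their residues are algebraically independent and $[\RR(Z_r) : \RR(\ov{\ell})] = \deg Z_r$. In a sum $\sum_\alpha c_\alpha(\ov{\ell})\, \ov{h}^\alpha$ with nonzero polynomials $c_\alpha$, the terms have the distinct values $v_r(\ov{h}^\alpha)$. So the value of the sum is the least of these. Put $K_0 = \RR(\ov{\ell}, \ov{h})$. It follows that:
\begin{itemize}
 \item[(a)] $\ov{\ell}, \ov{h}$ is a transcendence basis of $K$ over $\RR$;
 \item[(b)] the residue field of $v_r$ on $K_0$ is $\RR(\ov{\ell})$;
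 \item[(c)] the valuation ring of $v_r$ on $K_0$ is determined by the order that $\alpha \mapsto v_r(\ov{h}^\alpha)$ induces on $\ZZ^r$.
\end{itemize}
B\'ezout's inequality, applied to a general fiber of the map $(\ov{\ell}, \ov{h})$ on $Y$, gives $[K : K_0] \le \Delta^r \deg Y$. By the fundamental inequality for valuations \cite{EP}, a valuation ring of $K_0$ has at most $[K:K_0]$ extensions to $K$, each of residue degree at most $[K:K_0]$. Together with (b), this gives $\deg Z_r \le \Delta^r \deg Y$.

Now fix $Z_0, \dots, Z_{r-1}$, with its valuation $v_{r-1}$, and fix the tuple $\ov{h}$. Consider any finite collection of divisors $Z_r$ for which the values $v_r(h_i)$ are independent, and choose one $\ov{\ell}$ that is generic for all of them. If $v_{r-1}(\ov{h}^\alpha) \neq 0$, then $v_r(\ov{h}^\alpha)$ has the same sign. The remaining $\alpha$ form a fixed subgroup of $\ZZ^r$. This subgroup embeds in the value group $\ZZ$ of the last discrete valuation, so it has at most two orders. By (c), the valuations $v_r$ induce at most two valuation rings on $K_0$. Different divisors give different valuation rings on $K$, so the collection has at most $2 \Delta^r \deg Y$ members.

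There are at most $m^r$ tuples $\ov{h}$. So each flag has at most $2(m\Delta)^n \deg Y$ active extensions by one step. Since $r \le n$, the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_Lists}]
Fix the sets $\Omega(Z)$ once and for all. Consider all $Y \in \mathcal{Y}(S)$, all flags $Z_0 \supset \dots \supset Z_r$ on $Y$ that are active for $X_{S'}$, all $p \in \Omega(Z_r)$, and all lifts $\tilde{p} \in \Ord(Y)$ of $p$ along the flag such that $\Theta \in \tilde{p}$. For each of these, put into $L(S,S')$ the function that takes the value $1$ at $b$ exactly when $U_b \in \tilde{p}$. Lemmas \ref{Lem_Variety}, \ref{Lem_Residue} and \ref{Lem_Flags} give (i). Since $\tilde{p}$ is finitely satisfiable in $\Theta$, we have (ii).

Given a sample, choose $S$ and $Y$ by Lemma \ref{Lem_Variety}. The flag consisting of $Y$ alone is active for $V$. Take a longest flag $Z_0 \supset \dots \supset Z_r$ on $Y$ that is active for $V$, and write $\partial$ for its iterated residue. Then $\partial 1_V$ is nonzero and all of its residues vanish. By Lemma \ref{Lem_Residue}, $\partial 1_V(p) = 1$ for some $p \in \Omega(Z_r)$.

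This has two consequences. First, some lift $\tilde{p}$ of $p$ contains $V$. Second, by \eqref{Eq_Relation} modulo $2$, we have $\partial 1_{X_{S'}}(p) = 1$ for some $S' \subseteq B$ of size at most $d$, so the flag is active for $X_{S'}$. The function given by $\tilde{p}$ therefore lies in $L(S,S')$ and extends the sample.
\end{proof}

Proposition \ref{Prop_Lists} gives a scheme with $2d$ examples and $(2n)^{O(1)} \log(sd\Delta)$ bits. To replace the bits by fewer examples, we use Corollary 4 of \cite{ZRL}.

\begin{fact}[Zhou, Rong and Lin]\label{Fact_Finite}
A class of $N \ge 1$ concepts on an arbitrary domain, of VC-dimension at most $d$ with $d \ge 1$, has a compression scheme of size
\[
 O\big( d \, ( 1 + \max\{ 0, \ln(\ln(2N)/d) \} ) \big).
\]
\end{fact}

\begin{proof}[Proof of Theorem \ref{Thm_Semialg}]
By Proposition \ref{Prop_Lists} (ii), each nonempty $L(S,S')$ is a finite class of VC-dimension at most $d$. Fix a scheme for it by Fact \ref{Fact_Finite}. Since $|L(S,S')|$ is controlled, this scheme has size $O(d \log(n \log sd\Delta))$. Fact \ref{Fact_Bounds} (i) gives $2^d \le (sd\Delta)^{O(n)}$, so $d$ is polynomially bounded in $n \log s\Delta$. The size is therefore $O(d \log(n \log s\Delta))$.

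Given a sample of $\mathcal{C}$, choose $S$ and $S'$ as in Proposition \ref{Prop_Lists} (iii), and compress the sample by the scheme for $L(S,S')$. Send the result together with the examples at $S \cup S'$. Relative to a fixed linear order of $X$, three more bits for each example say whether it comes from $S$, from $S'$, and from the inner scheme. The reconstructor recovers $S$ and $S'$ and applies the rule for $L(S,S')$.
\end{proof}

Goldberg and Jerrum \cite{GJ} showed that classes evaluated by short real algorithms have polynomial VC-dimension. Their description of these classes yields the following corollary.

\begin{cor}\label{Cor_Algorithms}
Let $\mathcal{C}$ be a class of VC-dimension $d \ge 2$ whose concepts are indexed by $\theta \in \RR^n$. Suppose that, for each $b \in X$, the value of the concept at $b$ is computed from $\theta$ and real constants in at most $t \ge 2$ additions, subtractions, multiplications and sign tests. Then $\mathcal{C}$ has a compression scheme of size $O(d \log nt)$. If $n$ and $t$ are polynomially bounded in $d$, this is $O(d \log d)$.
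\end{cor}

\begin{proof}
For each $b$, the computation tree tests the signs of at most $3^t$ polynomials in $\theta$, each of degree at most $2^t$. Apply Theorem \ref{Thm_Semialg}.
\end{proof}

\section{Further Questions}

The table compares the results above with the earlier bounds for classes of VC-dimension $d$ given by $n$ variables.

\begin{center}
 \begin{tabular}{l c c}
  & Earlier & Here \\ \hline
  O-minimal, examples kept & $\min\{ n, O(d^2) \}$ & $d$ \\
  Polynomial-time real algorithms, size & $O(d^2)$ & $O(d \log d)$ \\
  Arbitrary classes, size & $O(d^2)$ & no change \\
 \end{tabular}
\end{center}

Lemma \ref{Lem_Continuation} uses that the boundary points of a definable set lie in the home sort, where dimension is additive. This can fail in weakly o-minimal theories, so our argument does not reach the other theories treated in \cite{Gui}.

\begin{ques}
If $T$ is dp-minimal, does every formula $\varphi$ have uniform definitions of types over finite sets with $O(\ID(\varphi))$ parameters?
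\end{ques}

In both main theorems the set of instances is arbitrary, but the set of concepts must be definable. If we keep only an arbitrary subset of $\Theta$, the VC-dimension may drop. The shorter relation \eqref{Eq_Relation} then holds only on that subset, and our proofs do not apply.

\begin{ques}
Does Theorem \ref{Thm_Semialg} hold for an arbitrary subset $\Theta$ of $\RR^n$?
\end{ques}

Finally, Theorem \ref{Thm_Omin} applies to the real exponential field, but the count in Lemma \ref{Lem_Flags} is algebraic. A singly exponential bound on $|\Psi|$ for Pfaffian formulas would extend Corollary \ref{Cor_Algorithms} to algorithms that also use exponentiation.

\end{document}
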